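\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FT}{\mathbf{T}}
\newcommand{\FL}{\mathbf{L}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
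\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\form}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Vlasov-Poisson-Landau system in a trap]{Relaxation to Thermal Equilibrium for the Vlasov-Poisson-Landau System in a Trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov-Poisson-Landau system with Coulomb collisions for a cloud of finite charge, held in $\R^3$ by an external potential and a constant magnetic field. Since the density vanishes at infinity, the collision frequency has no positive lower bound. We prove that thermal equilibria of arbitrary total charge are nonlinearly asymptotically stable, for a class of potentials with no symmetry, and we give an explicit algebraic rate of decay. For the Penning trap the exponent is optimal, up to the endpoint. Self-gravitating equilibria are covered whenever they are strictly stable in the thermodynamic sense. The estimates hold for every weak solution with Gaussian bounds. Such solutions exist globally, and they are unique for Lipschitz perturbations dominated by a small multiple of the equilibrium.
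\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cloud of like charges can be confined by static electric and magnetic fields. The physical theory of such plasmas rests on the premise that Coulomb collisions bring the cloud to a rigidly rotating thermal equilibrium \cite{DO}. To our knowledge this has not been proved for the Vlasov-Poisson-Landau system, even for small perturbations. The stability theory initiated in \cite{G12} needs a density bounded from below, and the nonlinear result of \cite{CHJ} on confinement concerns the harmonic potential with no self-consistent field. We solve the perturbative problem, for equilibria of any total charge, and we determine the rate of relaxation in the Penning trap.

\subsection{The equation and its reformulation}
The density $F(t,x,v)\ge0$ of particles with position $x\in\R^3$ and velocity $v\in\R^3$ satisfies
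\begin{equation}\label{VPL}
\pa_tF+\FT_0F-\ka\na U_F\cdot\na_vF=Q(F,F),\qquad F(0)=F_0,
\end{equation}
where
\[
\FT_0=v\cdot\na_x+(v\times B-\na V)\cdot\na_v,\qquad
U_F=\frac1{4\pi|x|}*\rho_F,\qquad \rho_F=\int F\,dv.
\]
Here $V(x)$ is the external potential, $B\in\R^3$ is constant, and $\ka\in\R$. The interaction is electrostatic for $\ka>0$ and gravitational for $\ka<0$. The Landau operator is
\begin{gather*}
Q(G,F)=\na_v\cdot\big(A[G]\na_vF-F\,\na_v\cdot A[G]\big)=A[G]:\na_v^2F+GF,\\
A[G]=\frac1{8\pi|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big)*_vG .
\end{gather*}

Put $H_G=\frac12|v|^2+V+\ka U_G$. An \emph{equilibrium} is a function $M$ such that $U_M$ is bounded and
\[
M=e^{-H},\qquad H=H_M=\tfrac12|v|^2+\phi,\qquad \phi=V+\ka U_M .
\]
The chemical potential is included in $V$. A temperature $\Theta$ is reduced to $1$ by passing to $\Theta^{-1/2}F(\Theta^{-1/2}t,x,\Theta^{1/2}v)$, which replaces $(V,B,\ka)$ by $(V/\Theta,B/\sqrt\Theta,\ka\Theta)$. For $\ka\geq0$ and the potentials considered below, there is exactly one equilibrium of each total charge, once the additive constant in $V$ is adjusted \cite{Dol}.

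We fix $M$ and write $F=M+g$. With
\[
\FT=\FT_0-\ka\na U_M\cdot\na_v,\qquad
\CP_G=\pa_t+\FT_0-\ka\na U_G\cdot\na_v-Q(G,\cdot),
\]
we have $\FT H=0$, and \eqref{VPL} becomes
\begin{equation}\label{pert}
\CP_Fg=S[g],\qquad S[g]=Q(g,M)-\ka M\,v\cdot\na U_g .
\end{equation}

Next we describe the conserved quantities. Let $\CV$ be the space of functions
\[
\psi=a(x)+b(x)\cdot v,\qquad b(x)=b_0+\Omega\times x,
\]
where $b_0,\Omega\in\R^3$ and $a$ is a polynomial of degree at most two. Let $\CI$ be the largest subspace of $\CV$ which is invariant under $\FT_0$. It contains the constants, and it may be larger if $V$ has an axis of symmetry or a harmonic direction. The total energy is
\[
\CH(F)=\iint F\big(\tfrac12|v|^2+V\big)\,dx\,dv+\frac\ka2\int|\na U_F|^2dx .
\]
We say that $F_0$ is \emph{compatible} with $M$ if
\begin{equation}\label{compat}
\CH(F_0)=\CH(M),\qquad \iint(F_0-M)\psi\,dx\,dv=0\quad\text{for all }\psi\in\CI .
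\end{equation}
These conditions are necessary for convergence to $M$; see Section \ref{sec.cons}. Their linearization defines the space
\[
\CC=\Big\{g:\ \iint g\psi\,dx\,dv=0\ \text{ for all }\psi\in\CI\oplus\R H\Big\}.
\]

\subsection{Notation and main results}
The letters $C$ and $\la$ stand for large and small positive constants. We write $X\sim Y$ if $\la Y\le X\le CY$, and we put $\jb{y}=(1+|y|^2)^{1/2}$ and $\mu=e^{-|v|^2/2}$. Integrals without a differential are over $\R^6$. We use
\[
\|g\|_\ga=\|e^{\ga H}g\|_{L^2(\R^6)},\qquad
\form{f,g}=\int f\Big(\frac gM+\ka U_g\Big).
\]
The form is symmetric, and $\form{g,g}=\|g\|_{1/2}^2+\ka\|\na U_g\|_{L^2}^2$. Our assumptions are the following.

\begin{itemize}
\item[(A1)] $V$ is smooth. For large $|x|$ one has $V\ge\la|x|^2$ and $|\na V|+|\na^2V|\le CV$. For some $p>0$ one has $\liminf_{|x|\to\infty}x\cdot\na V/V\ge p$.
\item[(A2)] There is no $a+b\cdot v\in\CV$ with $\ka U_M+2V+x\cdot\na V=a+b\cdot\na V$.
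\item[(A3)] $\form{g,g}\ge\la\|g\|_{1/2}^2$ for all $g\in\CC$ with $\|g\|_{1/2}<\infty$.
\end{itemize}

\begin{remark}\label{rem.ass}
Let $V$ be a polynomial of degree $p\ge2$ whose leading homogeneous part $V_p$ is positive away from the origin. Then (A1) holds. So does (A2) if $\ka\ne0$, because $U_M$ is positive and tends to zero, and hence is not a polynomial. If $\ka=0$ and $p>2$, then (A2) holds because $(\Omega\times x)\cdot\na V_p$ has mean zero on spheres while $(2+p)V_p$ does not.

Condition (A3) is automatic for $\ka\ge0$. For $\ka<0$ it says that the second variation of the entropy is definite when the conserved quantities are fixed, which is the thermodynamic criterion of \cite{LW}.
\end{remark}

The decay exponent is expressed through
\begin{equation}\label{rstar}
r_*=1+\frac18\Big(\sqrt{m^2+4p}-m\Big)^2>1,\qquad m=\limsup_{|x|\to\infty}\frac{|B\times x|}{\sqrt V}.
\end{equation}
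In particular $r_*=1+p/2$ if $B=0$ or if $V/|x|^2\to\infty$.

A \emph{solution} on $[0,T]$ is a function $F$ which satisfies \eqref{VPL} in the sense of distributions, with $\na_vF\in L^2_{\rm loc}([0,T]\times\R^6)$ and
\begin{equation}\label{class}
K^{-1}M^K\le F\le KM^{1/K}\quad\text{for some }K\geq 1.
\end{equation}
A global solution is a solution on every $[0,T]$, with $K$ depending on $T$. Solutions are locally H\"older continuous for $t>0$, by Lemma \ref{lem.holder}.

\begin{theorem}\label{thm.main}
Assume {\rm(A1)--(A3)}, and let $1/r_*<\be<1$ and $1<r<\be r_*$. There are positive constants $\eps_0,\ga_0,C$ with the following property. Suppose that $F_0$ is compatible with $M$, that $F_0\ge K^{-1}M^K$ for some $K\geq1$, and that
\begin{equation}\label{data}
|F_0-M|\le\eps M^\be,\qquad \eps\le\eps_0 .
\end{equation}
Then \eqref{VPL} has a global solution, and every solution satisfies
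\begin{equation}\label{decay}
|F(t)-M|\le C\eps\min\big\{M^\be,\ (1+t)^{-r}M^{\ga_0}\big\}.
\end{equation}
In particular, for $1\le q\le\infty$,
\[
\|F(t)-M\|_{L^q}+\|\na U_F(t)-\na U_M\|_{L^\infty}\le C\eps(1+t)^{-r}.
\]
\end{theorem}

The constants do not depend on $K$. For perturbations which are small relative to $M$ itself we obtain more.

\begin{theorem}\label{thm.uniq}
Assume {\rm(A1)--(A3)}. If $F_0$ is compatible with $M$ and $|F_0-M|\le\eps M$ with $\eps$ small enough, then every solution satisfies $|F(t)-M|\le C\eps M$ for all $t\geq0$. If also $M^{-1/2}\na_{x,v}F_0\in L^\infty$, then the solution is unique.
\end{theorem}

Our main example is the Penning trap. In the laboratory it has the magnetic field $B_0e_3$ and the saddle potential $\frac14\om_z^2(2x_3^2-|x_\perp|^2)$, where $x_\perp=(x_1,x_2,0)$ and $B_0>\sqrt2\,\om_z>0$. Let $\om_-<\om_+$ be the roots of $\om^2-B_0\om+\om_z^2/2$. In the frame rotating with angular velocity $-\om e_3$, the system is \eqref{VPL} with
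\begin{equation}\label{penning}
V=\tfrac12(\om_+-\om)(\om-\om_-)|x_\perp|^2+\tfrac12\om_z^2x_3^2+{\rm const},\qquad B=(B_0-2\om)e_3 .
\end{equation}
For $\om_-<\om<\om_+$ and $\ka>0$, Remark \ref{rem.ass} gives (A1)--(A3), and \eqref{rstar} becomes
\begin{equation}\label{rpen}
r_*=\frac{\om_+-\om_-}{\max\{\om_+-\om,\ \om-\om_-\}} .
\end{equation}
The canonical angular momentum is $P=(e_3\times x)\cdot v+\frac12(B_0-2\om)|x_\perp|^2$. The \emph{rigid rotor equilibria} of \cite{DO} are the solutions of
\begin{equation}\label{rotor}
M'=\exp(-\alpha_0-\alpha_1H_{M'}-\alpha_2P).
\end{equation}
They have temperature $1/\alpha_1$ and rotation frequency $\om+\alpha_2/\alpha_1$.

\begin{theorem}\label{thm.pen}
Consider \eqref{penning} with $\om_-<\om<\om_+$ and $\ka>0$. Let $r_*$ be given by \eqref{rpen}, and let $1/r_*<\be<1$ and $1<r<\be r_*$.

{\rm(i)} Let $B_0^2\ne6\om_z^2$. Suppose that $F_0\ge K^{-1}M^K$ for some $K\geq1$ and that \eqref{data} holds with $\eps$ small enough. No compatibility is assumed. Then \eqref{VPL} has a global solution, and every solution satisfies
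\[
\big\|F(t,x,v)-M'(x-X(t),v-\dot X(t))\big\|_{L^q}\le C\eps(1+t)^{-r},\qquad 1\le q\le\infty .
\]
Here $M'$ is a rigid rotor equilibrium determined by $F_0$, and the center of mass $X$ solves $\ddot X=\dot X\times B-\na V(X)$.

{\rm(ii)} There are data as in Theorem \ref{thm.main}, with $\eps$ arbitrarily small, for which every global solution satisfies $t^{r'}\|F(t)-M\|_{L^1}\to\infty$ for all $r'>\be r_*$.
\end{theorem}

When $B_0^2=6\om_z^2$ there are additional conserved quantities. Theorems \ref{thm.main} and \ref{thm.uniq} still apply in that case.

\subsection{Literature, new ideas, and open questions}
Guo proved the stability of Maxwellians on the torus for the Landau equation \cite{G02} and then for the Vlasov-Poisson-Landau system \cite{G12}. The latter result has been extended to the whole space \cite{SZ}, to bounded domains \cite{DGO}, and to the weakly collisional regime \cite{CLN}. In these works the equilibrium density is a positive constant.

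For linear equations with a confining potential and several collision invariants, exponential decay was obtained by Duan \cite{Du} and Duan--Li \cite{DLi}, and for general potentials by Carrapatoso, Dolbeault, H\'erau, Mischler, Mouhot and Schmeiser \cite{CDH}. There the collision operator does not depend on $x$, whereas the linearization of $Q$ at $M$ carries the factor $e^{-\phi}$. The authors of \cite{CDH} point out that nonlinear stability raises further difficulties.

The closest result to ours is that of Cao, He and Ji \cite{CHJ}. They prove nonlinear stability, with optimal rates, for the Landau equation in a harmonic potential without a self-consistent field. He, Ji and Li \cite{HJL} study equilibria and linear stability for the Boltzmann equation in radial anharmonic potentials. Confinement and a Poisson field have been treated together for the Fokker-Planck operator \cite{HT,ADLT}, where a heat bath acts with the same strength everywhere. In our problem $\phi$ contains $\ka U_M$, which is not small. The particle dynamics is therefore not explicit even when $V$ is quadratic.

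Our starting point is the work of Duan and Strain \cite{DS} on the Vlasov-Maxwell-Boltzmann system. By adding interactive functionals to the energy, they obtain a Lyapunov inequality whose rate $|k|^2/(1+|k|^2)^2$ degenerates at high frequency. They then exchange derivatives for algebraic decay, and close the nonlinear estimates in a time-weighted norm. We follow this scheme with the particle energy $H$ in place of the frequency. The interactive functional is built from the virial $x\cdot v$, the degenerate rate is $e^{-\theta H}$ with $\theta>1/r_*$, and Gaussian weights take the place of derivatives. The geometric fact behind this is that every orbit of large energy $H$ keeps returning to the region $\phi\le\theta H$; compare the control conditions in \cite{HKL}.

Two further difficulties arise. First, the field acts on remote particles which almost never collide, so that strongly weighted norms are controlled only once the field is known to be integrable in time. For the linearized system we prove both facts together. Second, where $\phi$ is large, the terms $\na U_g\cdot\na_vg$ and $Q(g,g)$ are not small compared with the linear diffusion. We keep them in the operator $\CP_F$ and use the virial a second time, to build a supersolution at high energy. The region of bounded energy is then treated by compactness, through a Liouville theorem which is dual to the linear decay estimate.

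Several tools come from earlier work. Gaussian barriers and the anisotropic rescaling of the Landau operator appear in \cite{CSS,HST}, and an $L^2$--$L^\infty$ theory in \cite{KGH}. The inclusion of the self-consistent potential in the weight is from \cite{G12}. The compactness argument for the macroscopic part follows \cite{G02}, and the analysis of undamped modes adapts that of \cite{CDH}. The passage from a Liouville theorem to an a priori estimate is classical; see \cite{Sim}.

Because of the compactness arguments, $\eps_0$ and $C$ are not explicit. We do not prove uniqueness for all the data in Theorem \ref{thm.main}. The endpoint $r=\be r_*$ and the heavier tails $\be\le1/r_*$ also remain open.

\subsection{Organization of the paper}
Section \ref{sec.me} contains the basic identities, the conservation laws and the analysis of undamped modes. Section \ref{sec.lin} proves linear decay and the Liouville theorem. Section \ref{sec.pt} gives local existence and the barrier estimates. The three theorems are proved in Section \ref{sec.nl}.

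From now on we assume (A1)--(A3). Given $\be$ and $r$ as in Theorem \ref{thm.main}, we fix
\begin{equation}\label{param}
\frac1{r_*}<\theta<\frac\be r,\qquad \ga_0=\be-r\theta>0,\qquad |g|_*=\|e^{\ga_0H/2}g\|_{L^\infty}.
\end{equation}

\section{Basic identities and moment equations}\label{sec.me}

\subsection{The coefficients}
Let $\ga>0$. If $|G(v)|\le\mu^\ga$, then
\begin{equation}\label{A.bd}
\jb v|A[G]|+\jb v^2|\na_vA[G]|+|A[G]v|+|A[G]v\cdot v|\le C_\ga .
\end{equation}
For the last two terms, note that the kernel evaluated at $v-v_*$ annihilates $v-v_*$, so that $v$ can be replaced by $v_*$ under the integral. Young's inequality gives
\begin{equation}\label{A.L2}
\|A[G]\|_{L^\infty_v}+\|\na_vA[G]\|_{L^2_v}\le C\|G\|_{L^1_v\cap L^2_v}.
\end{equation}
Write $A=A[G]$. Using $\na_v\cdot(\na_v\cdot A)=-G$, one computes
\begin{align}
\int Q(G,u)\varphi\,dv&=\int u\big(A:\na_v^2\varphi+2(\na_v\cdot A)\cdot\na_v\varphi\big)dv,\label{weakQ}\\
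\mu^{-\ga}Q(G,\mu^\ga)&=\ga^2Av\cdot v-\ga\tr A+G,\label{Qgauss}\\
\int f\mu^{-\ga}Q(G,\mu^\ga f)\,dv&=-\int A\na_vf\cdot\na_vf\,dv\label{Qen}\\
&\quad+\int\Big(\frac G2+\ga v\cdot(\na_v\cdot A)+\ga^2Av\cdot v\Big)f^2dv.\notag
\end{align}
The collision frequency is $\sigma=\tr A[M]$. The eigenvalues of $A[\mu]$ are of size $\jb v^{-3}$, $\jb v^{-1}$, $\jb v^{-1}$; see \cite{DeL,G02}. Hence
\begin{equation}\label{AM}
\sigma\sim e^{-\phi}\jb v^{-1},\qquad \la e^{-\phi}\jb v^{-3}I\le A[M]\le\sigma I .
\end{equation}
Moreover
\begin{equation}\label{AM2}
\na_v\cdot A[M]=-A[M]v,\qquad A[M]v\cdot v=\sigma-M,
\end{equation}
where the second identity is the divergence of the first.

We turn to the field. By the Hardy-Littlewood-Sobolev inequality,
\begin{equation}\label{U.L2}
\|\na U_g\|_{L^2}\le C\|\rho_g\|_{L^{6/5}}\le C_\ga\|g\|_\ga .
\end{equation}
If $\pa_t\rho_g+\na\cdot\int vg\,dv=0$, then the Newtonian kernel and $\phi\geq\la|x|^2-C$ give
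\begin{equation}\label{U.inf}
|U_g|+\jb x^2|\na U_g|+|\pa_tU_g|\le C_\ga\|e^{\ga H}g\|_{L^\infty}.
\end{equation}
The log-Lipschitz norm of $\na U_g$ in $x$ has the same bound. These estimates apply in particular to $g=M$.

All our energy estimates use the following standard fact, which is proved by mollification. Suppose that $u$ and $\na_vu$ are locally in $L^2$ and that $(\pa_t\pm v\cdot\na_x)u$ is locally in $L^2_{t,x}H^{-1}_v$. Then $u$ is continuous in time with values in $L^2_{\rm loc}$, and the chain rule holds for $u^2$ and $u_+^2$. To integrate over $\R^6$ we use cutoffs $\zeta_R=\zeta(H/R)$. They satisfy $\FT\zeta_R=0$ and $|\na_v^j\zeta_R|\le CR^{-j/2}$, so the errors they produce vanish as $R\to\infty$.

\subsection{Conservation laws}\label{sec.cons}
By \eqref{weakQ} and symmetrization, $Q(F,F)$ is orthogonal to $1$, $v$ and $|v|^2$. Thus solutions satisfy the continuity equation and conserve $\CH$. If $b=b_0+\Omega\times x$, then $(b(x)-b(y))\cdot(x-y)=0$, and so
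\begin{equation}\label{torque}
\int\big(\rho_f\,b\cdot\na U_g+\rho_g\,b\cdot\na U_f\big)dx=0 .
\end{equation}
It follows that $\frac d{dt}\int F\psi=\int F\,\FT_0\psi$ for $\psi\in\CV$. The moments of $g$ against $\CI$ therefore solve a closed linear differential system. For compatible data we obtain, at all times,
\begin{equation}\label{cons}
\int g\psi=0\quad(\psi\in\CI),\qquad \int gH=-\frac\ka2\|\na U_g\|_{L^2}^2 .
\end{equation}
The differential system preserves a norm, since $\FT_0$ is skew in $L^2(\mu e^{-V})$. Hence \eqref{decay} cannot hold unless \eqref{compat} does.

We shall study the linearized equation together with its adjoint:
\begin{equation}\label{lin}
\pa_tg\pm M\,\FT\Big(\frac gM+\ka U_g\Big)=\FL g,\qquad \FL g=Q(M,g)+Q(g,M).
\end{equation}
The transport term equals $\pm(\FT g+\ka Mv\cdot\na U_g)$, and the sign $+$ gives the linearization of \eqref{pert}. With respect to $\form{\cdot,\cdot}$, the transport term is skew and $\FL$ is symmetric. By \eqref{torque}, solutions of \eqref{lin} satisfy $\frac d{dt}\int g\psi=\pm\int g\,\FT_0\psi$ for $\psi\in\CV$, and they conserve $\int gH$. So $\CC$ is invariant for both signs.

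\subsection{Undamped modes}
Let $\FP g$ be the function $M(a+b\cdot v+c|v|^2)$, with coefficients depending on $(t,x)$, whose velocity moments against $1,v,|v|^2$ are those of $g$. Then $\FL\FP=0$.

\begin{lemma}\label{lem.rigid}
Let $g$ solve \eqref{lin} on an open time interval in the sense of distributions, with $\int\|g\|_\ga^2dt<\infty$ for some $\ga>0$. If $g=\FP g$ and $g(t)\in\CC$ for almost every $t$, then $g=0$.
\end{lemma}

\begin{proof}
Since $\FL g=0$, reversing time reduces us to the sign $+$. After mollifying in time we may assume that $g$ is smooth in $t$. Write $g/M+\ka U_g=a+b\cdot v+cH$. Then
\[
(\pa_t+\FT)(a+b\cdot v+cH)=\ka\pa_tU_g .
\]
Comparing powers of $v$, we get
\begin{gather}
\na c=0,\qquad \pa_ib_j+\pa_jb_i=-\dot c\,\de_{ij},\qquad \pa_tb+\na a+B\times b=0,\label{mom1}\\
\pa_ta+\dot c\,\phi-b\cdot\na\phi=\ka\pa_tU_g .\label{mom2}
\end{gather}
By \eqref{mom1}, $b=\tilde b-\frac12\dot c\,x$ with $\tilde b=b_0(t)+\Omega(t)\times x$, and $a$ is a polynomial in $x$ of degree at most two.

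The continuity equation reads $\pa_t\rho_g=-\na\cdot(\rho_Mb)$. The operator $\tilde b\cdot\na$ commutes with $\Delta$, and $-\Delta(x\cdot\na U_M+U_M)=\na\cdot(\rho_Mx)$. Therefore
\[
\pa_tU_g=-b\cdot\na U_M+\tfrac12\dot c\,U_M,
\]
as the difference of the two sides is harmonic and belongs to $L^6$. Now \eqref{mom2} becomes
\[
\tfrac12\dot c\,\big(\ka U_M+2V+x\cdot\na V\big)=\tilde b\cdot\na V-\pa_ta .
\]
By (A2), $\dot c=0$. This identity and \eqref{mom1} then say that $\psi(t)=a+b\cdot v\in\CV$ solves $\pa_t\psi+\FT_0\psi=0$. The span of the $\psi(t)$ is thus invariant under $\FT_0$, so $\psi(t)\in\CI$. Finally $\|g\|_{1/2}<\infty$ and $\form{g,g}=\int g(\psi+cH)=0$. By (A3), $g=0$.
\end{proof}

\section{The linearized system}\label{sec.lin}

\subsection{Time-decay properties}
In this section a solution of \eqref{lin} is a distributional solution such that $\na_vg\in L^2_{\rm loc}$ and $\|g(t)\|_\ga$ is locally bounded in $t$ for some $\ga\in(0,1)$.

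\begin{theorem}\label{thm.lin}
Let $\frac{1+\theta}2<\ga<1$, and let $g_0\in\CC$ with $\|g_0\|_\ga<\infty$. For either sign, \eqref{lin} has a solution with $g(0)=g_0$ and
\[
\|g(t)\|_\ga+(1+t)^{(\ga-1/2)/\theta}\|g(t)\|_{1/2}\le C\|g_0\|_\ga,\qquad t\ge0 .
\]
\end{theorem}

The nonlinear argument uses this theorem only through the next statement.

\begin{corollary}\label{cor.liou}
Let $g$ solve \eqref{lin} on $(-\infty,0]$ with the sign $+$. If $|g|\le Ce^{-\ga_0H}$ and $g(0)\in\CC$, then $g(0)=0$.
\end{corollary}

\subsection{A Lyapunov inequality with degenerate rate}

\subsubsection{Estimate on the microscopic part}
If $\|g\|_{1/2}$ is locally bounded, then
\begin{equation}\label{Hthm}
\frac12\frac d{dt}\form{g,g}+\CD(g)=0,\qquad
\CD(g)=-\int\frac{g\,\FL g}M\ge\la\int\sigma\frac{|g-\FP g|^2}M .
\end{equation}
The inequality is the coercivity estimate for the linearized Landau operator \cite{DeL,G02}, applied at each $x$ and multiplied by $e^{-\phi}$.

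\subsubsection{Estimate on the particles of high energy}
Let
\[
\chi=\de_1e^{-\theta H}x\cdot v,
\]
where $\de_1>0$ is so small that $|\chi|\le\frac12$. By (A1), $\chi$ and its first two derivatives in $v$ are $O(e^{-\theta H/2})$.

\begin{lemma}\label{lem.vir}
On $\R^6$ one has $\FT\chi\le-\la\jb He^{-\theta H}+Ce^{-\la H}\sigma$.
\end{lemma}

\begin{proof}
Since $\sigma$ is positive and continuous, only large $H$ need be considered. We have $\FT\chi=\de_1e^{-\theta H}\FT(x\cdot v)$ and
\[
\FT(x\cdot v)=|v|^2+v\cdot(B\times x)-x\cdot\na\phi .
\]
Fix $\theta_1\in(1/r_*,\theta)$. Suppose first that $\phi\ge\theta_1H$, and put $s=|v|/\sqrt\phi$. By (A1) and \eqref{U.inf},
\[
\FT(x\cdot v)\le\big(s^2+ms-p+o(1)\big)\phi\qquad(H\to\infty).
\]
Here $s^2\le2(1/\theta_1-1)<2(r_*-1)$, and $\sqrt{2(r_*-1)}$ is the positive root of $s^2+ms-p$. Thus $\FT(x\cdot v)\le-\la H$.

If $\phi<\theta_1H$, then $\FT(x\cdot v)\le CH$ and $\sigma\ge\la H^{-1/2}e^{-\theta_1H}$. Hence $He^{-\theta H}\le Ce^{-\la H}\sigma$, and the claim follows in this case too.
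\end{proof}

The interactive functional is $\int\chi e^{2\ga H}g^2$. With the sign of \eqref{lin}, put
\[
\CE_\ga(g)=\int(1\pm\de_2\chi)e^{2\ga H}g^2\sim\|g\|_\ga^2 .
\]

\begin{lemma}\label{lem.lyap}
Let $0<\ga<1$, $0<\ga'\le\ga$ and $2\ga-1<\ga''\le\ga$. If $\de_2>0$ is small, then every solution with $\|g\|_\ga$ locally bounded satisfies, with $f=e^{\ga H}g$,
\begin{equation}\label{lyap}
\frac d{dt}\CE_\ga(g)+\la\int\Big(A[M]\na_vf\cdot\na_vf+(\sigma+e^{-\theta H})f^2\Big)\le C\|g\|_{\ga'}\|g\|_{\ga''}.
\end{equation}
\end{lemma}

\begin{proof}
The function $f$ solves
\[
\pa_tf\pm\FT f=L_1f+L_2f\mp\ka e^{(\ga-1)H}v\cdot\na U_g,
\]
where $L_1f=e^{\ga H}Q(M,g)$ and $L_2f=e^{\ga H}Q(g,M)$. Put
\[
D=\int\big(A[M]\na_vf\cdot\na_vf+\sigma f^2\big),\qquad J=\int e^{-\phi}\jb v^{-2}f^2 .
\]
By \eqref{Qen} and \eqref{AM2},
\[
\int fL_1f\le-\ga(1-\ga)D+CJ .
\]
We also have
\[
L_1f=\na_v\cdot(A[M]\na_vf)+(1-2\ga)A[M]v\cdot\na_vf+O(\sigma)f .
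\]
Since $\chi$ and $\na_v\chi$ are bounded, \eqref{AM} and \eqref{AM2} give $|\int\chi fL_1f|\le CD$. By \eqref{A.L2},
\[
|L_2f|\le Ce^{-\phi}\jb v^2\mu^{1-\ga}\|\jb v^{-1}f\|_{L^2_v}+M|f|,
\]
so that $\int|fL_2f|\le CJ$. By \eqref{U.L2}, the field contributes at most
\[
C\int e^{(2\ga-1)H}|v||g||\na U_g|\le C\|g\|_{\ga''}\|g\|_{\ga'} .
\]
The transport contributes $\de_2\int(\FT\chi)f^2\le-\la\de_2\int e^{-\theta H}f^2+C\de_2D$. For small $\de_2$ we obtain \eqref{lyap} with the extra term $CJ$ on the right.

At each point either $|v|^2\ge(1-\theta)H$ or $\phi\ge\frac{1+\theta}2H$. Hence
\[
e^{-\phi}\jb v^{-2}\le C\jb H^{-1/2}(\sigma+e^{-\theta H}).
\]
For large $R$, the part of $CJ$ with $H>R$ is absorbed on the left. The remaining part is at most $C\|g\|_{\ga'}\|g\|_{\ga''}$.
\end{proof}

On test functions, the same computation with $\de_2=0$ is a G\aa rding inequality. Lions' variant of the Lax-Milgram lemma \cite{Lio} and Gronwall's inequality then give, whenever $\|g_0\|_\ga<\infty$, a unique solution with $\|g(t)\|_\ga\le Ce^{Ct}\|g_0\|_\ga$.

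\subsubsection{Estimate on the macroscopic part}
Put $\ga_1=\frac{1-\theta}2$ and $N(t)=\|g(t)\|_{\ga_1/2}$.

\begin{lemma}\label{lem.int}
If $g_0\in\CC$ and $\|g_0\|_{1/2}<\infty$, then for all $t\ge0$
\begin{equation}\label{intdec}
\int_t^\infty\|g(\tau)\|_{\ga_1}^2d\tau\le C\|g(t)\|_{1/2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that for each $\eta>0$ there is $C_\eta$ such that all such solutions satisfy
\begin{equation}\label{obs}
\int_1^2N^2dt\le\eta\int_0^3\|g\|_{\ga_1}^2dt+C_\eta\int_0^3\CD(g)\,dt .
\end{equation}
Otherwise there are solutions $g_n$ for which the left side is $1$, while $\int_0^3\|g_n\|_{\ga_1}^2dt\le1/\eta$ and $\int_0^3\CD(g_n)dt\to0$. Along a subsequence, $g_n$ converges weakly to a distributional solution $g$ with values in $\CC$. By \eqref{Hthm}, $g_n-\FP g_n\to0$ in $L^2_{\rm loc}$. Hence $g=\FP g$, and $g=0$ by Lemma \ref{lem.rigid}.

The sequence $g_n$ is locally bounded in $L^2$, and $(\pa_t\pm v\cdot\na_x)g_n$ is locally bounded in $L^2_{t,x}H^{-2}_v$. By the averaging lemma \cite{DPL}, $\int g_n\varphi(v)dv$ is then relatively compact in $L^2_{\rm loc}((0,3)\times\R^3)$ for each $\varphi\in C_c^\infty$. The Gaussian weight controls large velocities, so $\FP g_n\to0$ in $L^2_{\rm loc}$, and the same holds for $g_n$. Since $\ga_1/2<\ga_1$, the left side of \eqref{obs} tends to zero. This contradiction proves \eqref{obs}.

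Now integrate \eqref{lyap} over $[t,t+n]$, with $\ga=\frac12$ and $\ga'=\ga''=\ga_1/2$:
\[
\int_t^{t+n}\|g\|_{\ga_1}^2d\tau\le C\|g(t)\|_{1/2}^2+C\int_t^{t+n}N^2d\tau .
\]
By \eqref{Hthm} and (A3), both $\sup_{\tau\ge t}N^2(\tau)$ and $\int_t^\infty\CD(g)d\tau$ are at most $C\|g(t)\|_{1/2}^2$. We use the first bound on the first and last unit intervals, and translates of \eqref{obs} on the others. Taking $\eta$ small and letting $n\to\infty$ gives \eqref{intdec}.
\end{proof}

\subsection{Proof of the linear decay}

\begin{proof}[Proof of Theorem \ref{thm.lin}]
Write $\ga=\frac12+s\theta$, so that $s>\frac12$. Fix $T$, and put
\[
K=\sup_{t\le T}\|g(t)\|_\ga,\qquad E(t)=\form{g(t),g(t)}\sim\|g(t)\|_{1/2}^2 .
\]
By H\"older's inequality, $E^{1+\frac1{2s}}\le CK^{1/s}\|g\|_{\ga_1}^2$ on $[0,T]$. Since $E$ is nonincreasing, \eqref{intdec} gives
\[
tE(2t)^{1+\frac1{2s}}\le CK^{1/s}E(t),\qquad 2t\le T .
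\]
For $y(t)=t^{2s}E(t)/K^2$ this reads $y(2t)^{1+\frac1{2s}}\le Cy(t)$. As $y\le C$ for $t\leq1$, induction shows that $y\le C$ on $[0,T]$. Thus
\begin{equation}\label{Edec}
E(t)\le CK^2(1+t)^{-2s},\qquad t\le T .
\end{equation}
Using \eqref{intdec} again, we get $\int_t^{2t}Nd\tau\le Ct^{1/2}E(t)^{1/2}\le CKt^{\frac12-s}$ for $t\le T$. Summation over dyadic intervals gives, for any $T_0\ge1$,
\[
\int_0^TN\,dt\le CT_0\|g_0\|_\ga+CKT_0^{\frac12-s}.
\]
On the other hand, \eqref{lyap} with $\ga'=\ga_1/2$ and $\ga''=\ga$ yields $K\le C\|g_0\|_\ga+C\int_0^TNdt$. Choosing $T_0$ large, we conclude that $K\le C\|g_0\|_\ga$ with $C$ independent of $T$. Together with \eqref{Edec}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.liou}]
Let $f_0\in C_c^\infty\cap\CC$, and let $f$ solve \eqref{lin} with the sign $-$ and $f(0)=f_0$. Theorem \ref{thm.lin}, with $\ga$ close to $1$, and interpolation give $\|f(t)\|_{1-\ga_0/2}\to0$. The norms $\|g(t)\|_{\ga_0/2}$ are bounded.

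The two equations are adjoint, so $\form{f(t),g(-t)}$ is constant. The integrations by parts are justified because the dissipation in \eqref{lyap} is locally integrable in time, for $g$ with exponent $\ga_0/2$ and for $f$ with exponent $1-\ga_0/2$. Therefore
\[
|\form{f_0,g(0)}|\le C\|f(t)\|_{1-\ga_0/2}\|g(-t)\|_{\ga_0/2}\to0 .
\]
The function $g(0)/M+\ka U_{g(0)}$ thus annihilates $C_c^\infty\cap\CC$. It must then belong to the finite-dimensional space $\CI\oplus\R H$. In particular $\|g(0)\|_{1/2}<\infty$, and $\form{g(0),g(0)}=0$ because $g(0)\in\CC$. Now apply (A3).
\end{proof}

\section{Pointwise estimates on the nonlinear system}\label{sec.pt}

\subsection{Comparison and local existence}
Let $G$ satisfy \eqref{class} on $[0,T]$. By \eqref{A.bd}, $A[G]$ and $\na_vA[G]$ are bounded. By the lower bound in \eqref{class}, $A[G]$ is locally uniformly elliptic.

\begin{lemma}\label{lem.comp}
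Let $u\in L^2((0,T)\times\R^6)$, with $\na_vu$ and $\CP_Gu$ in $L^2_{\rm loc}([0,T]\times\R^6)$. If $u(0)\le0$ and $\CP_Gu\le0$ almost everywhere on $\{u>0\}$, then $u\le0$.
\end{lemma}

\begin{proof}
The chain rule gives $\CP_G(u_+^2)\le2u_+\CP_Gu+Gu_+^2\le Cu_+^2$. Test with $\zeta_R$, use \eqref{weakQ}, and let $R\to\infty$. We get $\|u_+(t)\|_{L^2}^2\le C\int_0^t\|u_+\|_{L^2}^2d\tau$, so $u_+=0$.
\end{proof}

We need the H\"older estimate of Golse, Imbert, Mouhot and Vasseur \cite{GIMV}, which we state together with the local energy inequality.

\begin{lemma}\label{lem.holder}
Let $O\subset\R^6$ be open and bounded. Let $u$ be bounded on $(t_1,t_2]\times O$, with $\na_vu\in L^2$, and let
\[
(\pa_t+v\cdot\na_x)u=\na_v\cdot(A\na_vu)+b\cdot\na_vu+h,
\]
where $A$ is symmetric, $\Lambda^{-1}I\le A\le\Lambda I$ and $|b|\le\Lambda$. On each compact subset of $(t_1,t_2]\times O$ one has
\[
\|u\|_{C^\alpha}+\|\na_vu\|_{L^2}\le C\big(\|u\|_{L^\infty}+\|h\|_{L^\infty}\big),
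\]
where $\alpha>0$ and $C$ depend only on $\Lambda$ and on the sets.
\end{lemma}

This applies to $\CP_G$, since $Q(G,u)=\na_v\cdot(A[G]\na_vu)-(\na_v\cdot A[G])\cdot\na_vu+Gu$.

Our barriers come from the identity
\begin{equation}\label{barrier}
\CP_Ge^{-\ga H_G}=-\big(\ga\ka\,\pa_tU_G+\mu^{-\ga}Q(G,\mu^\ga)\big)e^{-\ga H_G}.
\end{equation}
By \eqref{A.bd} and \eqref{Qgauss}, the factor in parentheses is bounded in terms of $\ga$, $\|\pa_tU_G\|_{L^\infty}$ and the Gaussian upper bound on $G$. In particular, by Lemma \ref{lem.comp}, any solution with $F_0\le CM^\be$ satisfies $F\le C_FM^\be$ on $[0,T]$.

\begin{proposition}\label{prop.loc}
Let $c_0M^{\be'}\le F_0\le C_0M^\be$ with $c_0>0$. Then \eqref{VPL} has a solution on an interval $[0,T]$, which obeys bounds of the same form with the same exponents. The time $T$ depends on $\be$, $\be'$ and $C_0$, but not on $c_0$.
\end{proposition}

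\begin{proof}
Put $H_0=H_{F_0}$. Then $H_0-H$ is bounded in terms of $C_0$, and $c_1e^{-\be'H_0}\le F_0\le C_1e^{-\be H_0}$, with $C_1$ independent of $c_0$. Let $\CK$ be the set of $G\in L^1((0,T)\times\R^6)$ such that
\[
\tfrac12c_1e^{-\be'H_0}\le G\le2C_1e^{-\be H_0},\qquad |\pa_tU_G|\le L,\qquad U_G(0)=U_{F_0}.
\]
Here $L$ is the bound given by \eqref{U.inf} for functions which obey this upper bound and the continuity equation. The set $\CK$ is closed and convex, and it contains $F_0$.

For $G\in\CK$, consider the linear problem $\CP_GF=0$, $F(0)=F_0$. By \eqref{Qen} with $\ga=0$ and Lions' lemma, it has a solution with $F$ and $A[G]^{1/2}\na_vF$ bounded in $L^2$, uniformly in $G$. By Lemma \ref{lem.comp} this solution is unique, and by \eqref{barrier}
\[
c_1e^{-Ct}e^{-\be'H_G}\le F\le C_1e^{Ct}e^{-\be H_G}.
\]
We have $|H_G-H_0|\le|\ka|Lt$, and $F$ satisfies the continuity equation. So $F\in\CK$ if $T$ is small, independently of $c_1$.

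By Lemma \ref{lem.holder} and the upper bound, the map $G\mapsto F$ has relatively compact range in $L^1$. If $G_n\to G$ in $\CK$, the coefficients converge in $L^2_{\rm loc}$. Every limit point of the $F_n$ then solves the linear problem for $G$, so the map is continuous by uniqueness. Schauder's theorem gives a fixed point.
\end{proof}

\subsection{Time-weighted Gaussian estimates}
Let $F=M+g$ be a solution on $[0,T]$ with $|g(0)|\le\eps M^\be$. Define
\[
\CZ(T)=\sup_{0\le t\le T}(1+t)^r|g(t)|_* .
\]
By \eqref{A.bd}, \eqref{Qgauss} and \eqref{U.inf},
\begin{equation}\label{S.bd}
|H_F-H|+|\pa_tU_F|+\frac{|Q(g,M)|}M\le C|g|_*,\qquad |S[g]|\le C|g|_*e^{-\be H}.
\end{equation}
We begin with a bound for finite times.

\begin{lemma}\label{lem.gron}
Let $n(t)=\|e^{\ga_0H_F(t)/2}g(t)\|_{L^\infty}$. If $|g|_*\le K$ on $[0,T]$, then $n(t)\le e^{C_Kt}n(0)$.
\end{lemma}

\begin{proof}
Put $W=e^{-\ga_0H_F/2}$. By \eqref{barrier} and \eqref{S.bd}, $|\CP_FW|\le C'W$ and $|S[g]|\le C'nW$, with $C'$ depending on $K$. Let $k$ solve $\dot k=C'(k+n)$ with $k(0)=n(0)$. Lemma \ref{lem.comp}, applied to $\pm g-kW$, gives $n\le k$. Hence $\dot k\le2C'k$.
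\end{proof}

The next lemma is the pointwise counterpart of Lemma \ref{lem.lyap}.

\begin{lemma}\label{lem.halo}
If $\CZ(T)\le1$, then on $[0,T]$
\[
|g|\le C\big(\eps+\CZ(T)\big)\min\big\{e^{-\be H},\ (1+t)^{-r}e^{-\ga_0H}\big\},
\]
with $C$ independent of $T$ and of the solution.
\end{lemma}

\begin{proof}
\emph{Step 1.} For $\ga\in\{\ga_0,\be\}$ let $W_\ga=(1-\chi)e^{-\ga H_F}$. By \eqref{Qgauss} and \eqref{AM2},
\begin{align*}
e^{\ga H_F}\CP_FW_\ga={}&-\FT\chi+\ga(1-\ga)\sigma-(1-\ga^2)M+\mu^{-\ga}Q(M,\chi\mu^\ga)\\
&+\ka\na U_g\cdot\na_v\chi-\ga\ka(1-\chi)\pa_tU_g-\mu^{-\ga}Q\big(g,(1-\chi)\mu^\ga\big).
\end{align*}
The second line is $O(|g|_*)$, by \eqref{A.bd} and \eqref{U.inf}. The last term of the first line is $O(e^{-\la H}\sigma)$. Since $M=e^{-H}$ and $\theta<1$, Lemma \ref{lem.vir} shows that for large $H$
\begin{equation}\label{super}
\CP_FW_\ga\ge\big(\la He^{-\theta H}-C(1+t)^{-r}\big)W_\ga .
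\end{equation}

\emph{Step 2.} Let $w_1=W_\be$ and $w_2=(1+t)^{-r}W_{\ga_0}$, and set
\[
\Gamma=\frac{w_1w_2}{w_1+w_2}=\frac{W_\be}{1+y^r},\qquad y=(1+t)e^{-\theta H_F}.
\]
Then $\Gamma$ is comparable to the minimum in the statement. As a function of $(w_1,w_2)$ it is concave and homogeneous of degree one. Since $A[F]\ge0$, it follows that
\[
\frac{\CP_F\Gamma}\Gamma\ge\frac1{1+y^r}\frac{\CP_Fw_1}{w_1}+\frac{y^r}{1+y^r}\frac{\CP_Fw_2}{w_2}.
\]
The derivative of the time weight costs $\frac r{1+t}\frac{y^r}{1+y^r}\le\frac{ry}{1+t}\le Ce^{-\theta H}$. This is absorbed by the first term in \eqref{super} when $H$ is large. Put $k(t)=\exp\big(C_1\int_0^t(1+\tau)^{-r}d\tau\big)$, which is bounded because $r>1$. For large $C_1$ and $R$ we obtain
\[
\CP_F(k\Gamma)\ge\big(e^{-\theta H}+(1+t)^{-r}\big)\Gamma\qquad\text{on }\{H\ge R\}.
\]

\emph{Step 3.} By \eqref{S.bd}, on $\{H\geq R\}$,
\[
|S[g]|\le C\CZ(T)(1+t)^{-r}(1+y^r)\Gamma\le C\CZ(T)\big((1+t)^{-r}+e^{-\theta H}\big)\Gamma .
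\]
On $\{H\le R\}$ we have $|g|\le C\CZ(T)\Gamma$, and at $t=0$ we have $|g|\le C\eps\Gamma$. So, for large $C_2$, Lemma \ref{lem.comp} applies to $u=\pm g-C_2(\eps+\CZ(T))k\Gamma$.
\end{proof}

\section{Time decay for the nonlinear system}\label{sec.nl}

\subsection{Global existence and decay rates}

\begin{proposition}\label{prop.ap}
There are $\de_0\in(0,1)$ and $C_0$ with the following property. If $F$ is a solution on $[0,T]$ with compatible data, $|g(0)|\le\eps M^\be$ and $\CZ(T)\le\de_0$, then $\CZ(T)\le C_0\eps$.
\end{proposition}

\begin{proof}
Suppose not. Then there are solutions $F_n=M+g_n$ on $[0,T_n]$ such that $\CZ_n=\CZ_n(T_n)\to0$ and $\eps_n/\CZ_n\to0$. Choose $t_n\le T_n$ with $(1+t_n)^r|g_n(t_n)|_*\ge\CZ_n/2$. Lemma \ref{lem.gron} gives $|g_n(t)|_*\le C\eps_ne^{Ct}$, so $t_n\to\infty$. Set
\[
u_n(t)=\CZ_n^{-1}(1+t_n)^rg_n(t_n+t),\qquad -t_n/2\le t\le0 .
\]
By Lemma \ref{lem.halo}, $|u_n|\le Ce^{-\ga_0H}$. Since $|u_n(0)|_*\ge\frac12$, there is a fixed compact set on which $\sup|u_n(0)|\ge\la$.

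The function $u_n$ solves $\CP_{G_n}u_n=S[u_n]$ with $G_n=F_n(t_n+\cdot)$. As $\CZ_n\to0$, the coefficients $G_n$, $A[G_n]$, $\na_vA[G_n]$ and $\na U_{G_n}$ converge uniformly to those of $M$. On each compact set, Lemma \ref{lem.holder} therefore applies for large $n$ with constants independent of $n$. A subsequence converges locally uniformly on $(-\infty,0]\times\R^6$ to a solution $u$ of \eqref{lin} with the sign $+$. It satisfies $|u|\le Ce^{-\ga_0H}$ and $u(0)\ne0$.

By \eqref{cons}, $\int u_n(0)\psi=0$ for $\psi\in\CI$, and
\[
\Big|\int u_n(0)H\Big|\le C|g_n(t_n)|_*\,|u_n(0)|_*\to0 .
\]
Thus $u(0)\in\CC$, which contradicts Corollary \ref{cor.liou}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $F$ be any solution on $[0,T]$. The function $|g(t)|_*$ is continuous on $(0,T]$, by Lemma \ref{lem.holder} and the bound $F\le C_FM^\be$. Lemma \ref{lem.gron} and the uniform convergence $H_F(t)\to H_{F_0}$ give $\limsup_{t\to0}|g(t)|_*\le C\eps$, with $C$ independent of $F$. For small $\eps_0$, Proposition \ref{prop.ap} and continuity now imply $\CZ(T)\le C_0\eps$. Lemma \ref{lem.halo} gives \eqref{decay}.

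In particular $F(t)\le CM^\be$ with $C$ independent of $t$. Proposition \ref{prop.loc} can therefore be iterated with a fixed time step, and this produces a global solution.
\end{proof}

\subsection{Relative bounds and uniqueness}
We first record an interior gradient estimate. Let $O_\varrho=\{-\varrho<t\le0,\ |x|<\varrho,\ |v|<\varrho\}$.

\begin{lemma}\label{lem.grad}
There is an absolute constant $\de_3>0$ such that the following holds. Let $u$ be bounded on $O_1$, with $\na_vu\in L^2$, and let
\[
(\pa_t+v\cdot\na_x)u-A:\na_v^2u=b\cdot\na_vu+h,\qquad |A-I|\le\de_3,\quad |\na_vA|+|b|\le\Lambda,
\]
with $A$ symmetric. Then $\|\na_vu\|_{L^\infty(O_{1/2})}\le C_\Lambda(\|u\|_{L^\infty}+\|h\|_{L^\infty})$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the solution operator of $\pa_t+v\cdot\na_x-\Delta_v$ on $(-1,0)\times\R^6$ with zero initial data. The operator $\na_v^2\mathcal G$ is bounded on $L^q$ for $1<q<\infty$; see \cite{BCM}. By the explicit kernel and Young's inequality, $\na_v\mathcal G$ maps $L^q$ to $L^{\tilde q}$ when $0\le1/q-1/\tilde q<1/14$.

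Using a cutoff, extend $A$ from $O_{7/8}$ to the whole strip, with $|A-I|\le\de_3$. For small $\de_3$, a Neumann series gives a solution operator for $\pa_t+v\cdot\na_x-A:\na_v^2$ with the same mapping properties for $2\le q\le16$. If $\zeta$ is a cutoff supported in $O_{3/4}$, then $\zeta u$ solves this equation with a source bounded by $C(|u|+|\na_vu|+|h|)$ on the support of $\zeta$. Since $\na_vA$ is bounded, solutions in $L^2_{t,x}H^1_v$ are unique by the energy estimate. So $\zeta u$ is given by the solution operator.

Thus a bound for $\na_vu$ in $L^q$ yields one in $L^{\tilde q}$ on a smaller cylinder, with $1/\tilde q=1/q-1/16$. We start from the $L^2$ bound of Lemma \ref{lem.holder} and take eight steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.uniq}]
\emph{Step 1.} Theorem \ref{thm.main} applies, and it gives $|g(t)|_*\le C\eps(1+t)^{-r}$. Since $Q(F,\mu)=Q(g,\mu)$, \eqref{barrier} and \eqref{S.bd} show that $|\CP_Fe^{-H_F}|\le C|g|_*e^{-H_F}$. We compare $F$ with
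\[
(1\pm C\eps)\exp\Big(-H_F\pm C\int_0^t|g|_*d\tau\Big)
\]
and obtain $|g|\le C\eps M$.

\emph{Step 2.} We claim that
\begin{equation}\label{grad}
|\na_vg|\le C\eps\,k^{1/2}e^{\phi/2}\jb v^{5/2}M,\qquad k=\frac1t+\jb\phi .
\end{equation}
Fix $t_0>0$ and $(x_0,v_0)$, and write $\phi_0=\phi(x_0)$. For a small fixed $\de>0$ put
\[
\tau=\de\min\big\{t_0,\ \jb{\phi_0}^{-1}\jb{v_0}^{-2}\big\},\qquad \Sigma=\big(\tau A[M](x_0,v_0)\big)^{1/2}.
\]
By \eqref{AM}, $|\Sigma|\le C\de^{1/2}\jb{v_0}^{-1}$ and $|\Sigma||\Sigma^{-1}|\le C\jb{v_0}$. Let $E=-\na V-\ka\na U_F$, and let $X$ solve $\ddot X=E(t,X)+\dot X\times B$ with $(X,\dot X)(t_0)=(x_0,v_0)$. For $(s,y,w)\in O_1$ define $u(s,y,w)=g(t,x,v)$, where
\[
t=t_0+\tau s,\qquad x=X(t)+\tau\Sigma y,\qquad v=\dot X(t)+\Sigma w .
\]
By (A1), on this set $|v-v_0|\le C\de^{1/2}\jb{v_0}^{-1}$ and $|\phi-\phi_0|\le C\de$. By \eqref{A.bd} and \eqref{AM}, both $M$ and the quadratic form $A[M]$ vary there by a factor $1+O(\de^{1/2})$.

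Equation \eqref{pert} takes the form in Lemma \ref{lem.grad}, with
\begin{gather*}
A=\tau\Sigma^{-1}A[F]\Sigma^{-1},\qquad h=\tau(S[g]+Fg),\\
b=-\tau\Sigma^{-1}\big(E(t,x)-E(t,X)+(\Sigma w)\times B\big).
\end{gather*}
Step 1 gives $(1-C\eps)A[M]\le A[F]\le(1+C\eps)A[M]$. Hence $|A-I|\le C(\eps+\de^{1/2})\le\de_3$. Also $|\na_wA|\le C\jb{v_0}|\Sigma|\le C$, and $|u|+|h|\le C\eps M(x_0,v_0)$.

To bound $b$, put $d=\tau|\Sigma|$. The log-Lipschitz estimate and (A1) give
\[
|E(t,x)-E(t,X)|\le Cd\big(\jb{\phi_0}+|\log d|\big)\le Cd\big(\jb{\phi_0}+|\log\tau|\big).
\]
Therefore $|b|\le C\tau^2\jb{v_0}(\jb{\phi_0}+|\log\tau|)+C\tau\jb{v_0}\le C$. Lemma \ref{lem.grad} yields $|\Sigma\na_vg|\le C\eps M$, and \eqref{grad} follows from \eqref{AM}.

\emph{Step 3.} Let $F_1,F_2$ be two solutions. Their difference $w=F_1-F_2$ satisfies
\[
\CP_{F_1}w=Q(w,M)+Q(w,g_2)+\ka\na U_w\cdot\na_vF_2 .
\]
Put $f=e^{H_{F_1}/4}w$ and $Y=\|f\|_{L^2}^2$, and multiply the equation by $e^{H_{F_1}/4}f$. By \eqref{Qen}, \eqref{A.bd} and Step 1, the left side gives at least
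\[
\tfrac12\dot Y+\la\int e^{-\phi}\jb v^{-3}|\na_vf|^2-CY .
\]
By \eqref{A.L2}, the term $Q(w,M)$ contributes at most $CY$. Next write
\[
Q(w,g_2)=\na_v\cdot(A[w]\na_vg_2)-(\na_v\cdot A[w])\cdot\na_vg_2+wg_2 .
\]
The norms of $A[w]$ in \eqref{A.L2} are at most $Ce^{-\phi/4}\|f\|_{L^2_v}$. So, by \eqref{grad}, this term contributes at most
\[
C\eps\int k^{1/2}e^{-\phi/2}\mu^{1/2}|\na_vf|\,\|f\|_{L^2_v}+C\int(1+\eps k^{1/2})f^2 .
\]
By \eqref{U.L2} and \eqref{grad}, the field contributes at most $C(1+\eps t^{-1/2})Y$. Cauchy's inequality now gives $\dot Y\le C\eps^2Y/t+C\int\jb\phi f^2$.

Since $f^2\le C\eps^2e^{-3H/2}$, the quantity $Y$ is small, and $\int\jb\phi f^2\le RY+Ce^{-R}$ for all $R\ge1$. Taking $R=\log(1/Y)$, we find
\begin{equation}\label{osgood}
\dot Y\le\frac{C\eps^2}tY+CY\log\frac1Y .
\end{equation}

\emph{Step 4.} Apply the same energy identity to $\CP_{F_i}(F_i-F_0)=-\CP_{F_i}F_0$. The term $\na_v\cdot(A[F_i]\na_vF_0)$ is integrated by parts and estimated by Cauchy's inequality for the form $A[F_i]$. Because $|\na_{x,v}F_0|\le C'M^{1/2}$, all remaining integrals are bounded. Thus $\|F_i(t)-F_0\|_{1/4}^2\le C't$, and so $Y(t)\le C't$, with $C'$ depending on $F_0$.

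For small $s>0$ the function $Y+s$ also satisfies \eqref{osgood}. Hence $\ell=-\log(Y+s)$ obeys $\dot\ell+C\ell\ge-C\eps^2/t$. For $s\le t\le1$ this gives
\[
e^{Ct}\ell(t)\ge\ell(s)-C\eps^2e^C\log\frac1s\ge\big(1-C\eps^2e^C\big)\log\frac1s-\log(1+C').
\]
For small $\eps$, letting $s\to0$ shows that $Y=0$ on $[0,1]$. Osgood's lemma and \eqref{osgood} extend this to all times.
\end{proof}

\subsection{Decay rates in the Penning trap}
Here $V$ and $B$ are given by \eqref{penning}. By uniqueness of the equilibrium, $U_M$ is even and axisymmetric. In particular $\FT P=\FT_0P=0$.

\begin{proof}[Proof of Theorem \ref{thm.pen}{\rm(i)}]
\emph{Step 1.} We show that $\CI$ is spanned by $P$ and the affine functions of $(x,v)$. These functions belong to $\CI$. Since $\FT_0$ preserves homogeneous polynomials of each degree, it remains to find the homogeneous quadratic solutions $\psi(t)\in\CV$ of $\pa_t\psi+\FT_0\psi=0$.

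A change of rotating frame preserves $\CV$, so we may take $\om=B_0/2$, for which $B=0$. The equation becomes $\dot\Omega\times x+\na a=0$ and $\pa_ta=(\Omega\times x)\cdot\na V$. Taking the curl gives $\dot\Omega=0$. Hence $a=0$ and $(\Omega\times x)\cdot\na V=0$. In this frame $V$ is isotropic only if $B_0^2=6\om_z^2$, so $\Omega$ is parallel to $e_3$.

\emph{Step 2.} The constants in Theorem \ref{thm.main} can be chosen uniformly when $B_0$, $\om_z$, $\om$, $\ka$ and the constant in $V$ stay close to given values. To see this, note that $U_M$ depends smoothly on these parameters in $L^\infty$, by the implicit function theorem. Indeed the linearization $U\mapsto U+\ka(-\Delta)^{-1}(\rho_MU)$ is a compact perturbation of the identity, and it is injective for $\ka>0$. As $r_*$ is continuous, Lemmas \ref{lem.vir}, \ref{lem.gron} and \ref{lem.halo} hold with the same $\theta$ and with uniform constants.

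In the proof of Proposition \ref{prop.ap} we may then let the parameters depend on $n$ and converge to the given values. The limit $u$ solves \eqref{lin} for the given values, and $u(0)\in\CC$ by Step 1. The contradiction is the same.

\emph{Step 3.} Let $X$ solve $\ddot X=\dot X\times B-\na V(X)$, starting from the mean position and velocity of $F_0$, which are $O(\eps)$. Since $\na V$ is linear, $\tilde F=F(t,x+X,v+\dot X)$ solves \eqref{VPL} exactly when $F$ does. The first moments of $\tilde F_0$ vanish.

As in Step 2, \eqref{rotor} has a solution $M'$ which depends smoothly on $\alpha$ near $(0,1,0)$. We claim that
\[
\alpha\mapsto\Big(\int M',\ \CH(M'),\ \int M'P\Big)
\]
is a local diffeomorphism. The variation $g$ of $M'$ in a direction $\dot\alpha$ satisfies $g/M+\ka U_g=-\dot\alpha_0-\dot\alpha_1H-\dot\alpha_2P$. If the three quantities have zero variation, then $\form{g,g}=0$. So $g=0$ and $\dot\alpha=0$, which proves the claim.

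We can therefore choose $\alpha=(0,1,0)+O(\eps)$ so that $M'$ has the charge, energy and angular momentum of $\tilde F_0$. Its first moments vanish by symmetry. Fix $\be_1<\be$ with $r<\be_1r_*$. For small $\eps$ we have $|\tilde F_0-M'|\le C\eps(M')^{\be_1}$. Pass to the frame rotating with $M'$, and normalize its temperature. By Step 1 the data are compatible with $M'$, and by Step 2 we may apply Theorem \ref{thm.main} with $\be_1$ in place of $\be$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pen}{\rm(ii)}]
Choose $\varphi_j\in C_c^\infty$ dual to a basis of $\CI\oplus\R H$. For small $\eta>0$, the implicit function theorem gives $c_j=O(\eta)$ such that
\[
F_0=M+\eta M^\be+\sum_jc_j\varphi_j
\]
is compatible with $M$. Then $F_0\ge M/2$, and \eqref{decay} holds with $\eps=O(\eta)$.

Let $\om'$ be the one of $\om_\pm$ which is closer to $\om$. The function $J=H+(\om'-\om)P$ satisfies $\FT J=0$ and
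\[
J=\tfrac12|v+(\om'-\om)e_3\times x|^2+\tfrac12\om_z^2x_3^2+O(1).
\]
Where the two squares vanish, \eqref{penning} and \eqref{rpen} give $H=r_*\phi+O(1)$.

Fix a small $\de>0$. Let $\zeta_0$ be a smooth function with values in $[0,1]$, positive exactly on $(1,1+\de)\times(-\de,\de)$. For large $\Lambda$ put
\[
\zeta=e^{\be H}\zeta_0(H/\Lambda,J/\Lambda),
\]
so that $\FT\zeta=0$. By scaling, the support of $\zeta$ has measure $O(\Lambda^3)$, and $\int g(0)\zeta\ge\la_\de\eta\Lambda^3$. On this support,
\[
\phi\ge\theta'\Lambda,\qquad |x|^2\ge\la\Lambda,\qquad F|\na_v^j\zeta|\le C\Lambda^{j/2}\quad(j=1,2),
\]
where $\theta'=1/r_*-C\sqrt\de$. By \eqref{weakQ},
\[
\frac d{dt}\int g\zeta=\int F\Big(A[F]:\na_v^2\zeta+\big(2\na_v\cdot A[F]-\ka\na U_g\big)\cdot\na_v\zeta\Big).
\]
Using \eqref{A.bd}, \eqref{U.inf} and \eqref{decay}, we bound the absolute value of the right side by
\[
C\Lambda^3\Big(\Lambda e^{-\theta'\Lambda}+(1+t)^{-r}\big(\Lambda e^{-\ga_0\theta'\Lambda}+\Lambda^{-1/2}\big)\Big).
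\]
Given a large $t$, choose $\Lambda$ so that $t=e^{(\theta'-\de)\Lambda}$. The integral of this bound over $[0,t]$ is $o(\Lambda^3)$. Hence $\int g(t)\zeta\ge\frac12\la_\de\eta\Lambda^3\geq1$, and
\[
\|g(t)\|_{L^1}\ge e^{-\be(1+\de)\Lambda}=t^{-\be(1+\de)/(\theta'-\de)} .
\]
As $\de\to0$, the number $\be(1+\de)/(\theta'-\de)$ tends to $\be r_*$. This proves the assertion.
\end{proof}

\end{document}
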